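\documentclass[runningheads,envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dL}{\textsf{dL}}
\newcommand{\Safe}{\mathrm{Safe}}
\newcommand{\TM}{\mathcal{T}}
\newcommand{\jets}{\mathfrak{J}}
\newcommand{\jet}{\mathrm{jet}\,}
\newcommand{\ngt}{\mathrm{neg}}
\newcommand{\get}{\mathsf{get}}

\begin{document}
\title{Robust Safety of Differential Equations Is Undecidable on Compact Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
This paper shows that topological robustness, which makes hybrid systems reachability completely axiomatizable, cannot do the same for safety.
For some finite $r$, there is a $C^r$-open set of vector fields on a ball in $\R^6$ in which \emph{every} rational polynomial field has an undecidable safety problem.
The answer to each hard instance is unchanged by \emph{all} sufficiently $C^r$-small perturbations.
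Consequently, for every sound effective calculus there is an open set of polynomial differential equations that are all safe, while none is provably safe.
The proof constructs a machine that simulates itself with a smaller systematic error.
\end{abstract}

\section{Introduction}

Undecidability limits the verification of hybrid systems, but it is widely hoped that this limit only concerns models that depend on infinitely precise constants.
Abou El Wafa and Platzer \cite{AP} confirmed this hope for reachability: every valid strict sentence of their robust reachability fragment of differential dynamic logic (\dL) is provable.
Their notion of robustness is topological.
The semantics stays exact, and truth only has to persist under small changes.
They leave unbounded safety for future work.

For safety, strict inequalities alone cannot suffice, because flows on compact spaces can simulate Turing machines \cite{Moore90,CMP}.
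Those simulations, however, store the tape in ever finer digits of the state and rely on an exactly prescribed vector field.
The real question is whether safety is provable whenever it holds \emph{for all nearby vector fields}, as one would demand of a model whose constants have been measured.
Moore conjectured that finite-dimensional universal computation cannot be stable under perturbation \cite{Moore98}.
Results on noise point the same way: on a compact space, safety that withstands time-varying noise is semi-decidable \cite{Fraenzle,AB,BGH}.

This paper answers the question negatively.
Universal computation persists on an open set of flows on a compact ball, without guards, resets, symmetries or invariant boundaries.
A perturbed vector field differs from noise in that it makes the same error whenever the state returns to the same place, so its errors can be made to cancel.
The difficulty is that the mechanism which organizes the cancellation is part of the same flow and is perturbed too.

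\subsubsection{Contributions.}
First, sequences of elementary operations are constructed that cancel unknown smooth errors to first order (Section~\ref{sec:words}).
Second, a machine is shown to generate these sequences itself, so that it simulates a copy of itself with at most half the error (Section~\ref{sec:self}).
Third, iterating this simulation gives undecidability on an open set of vector fields, and open sets of unprovably safe systems for every sound effective calculus (Section~\ref{sec:main}).

\subsubsection{Related Work.}
Completeness for robust safety of differential equations is known on bounded time horizons \cite{PQ}.
Robustness against noise gives quasi-decidability and barrier certificates \cite{Ratschan14,Ratschan18}.
Henzinger and Raskin \cite{HR} prove undecidability when trajectories are perturbed but the model is exact.
The perturbation-tolerant simulations of \cite{GCB} use an unbounded state space.
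Cotler and Rezchikov \cite{CR} construct a universal diffeomorphism of the disc that tolerates errors in the initial state.
Their conjecture on generic systems uses a stricter notion of simulation and is not addressed here.

Several ideas in the proof are borrowed.
Error suppression by hierarchical self-simulation is due to G\'acs \cite{Gacs}.
Cancelling systematic errors by conjugation is the principle of dynamically corrected quantum gates \cite{KV}.
Hiding a control state from low-degree observations resembles masking in cryptography \cite{ISW}.
The generation of jets by shears follows Anders\'en and Lempert \cite{AL}, and the use of rescaled iterates to realize prescribed maps is related to Turaev's universal maps \cite{Turaev}.

\section{Robust Safety and Perturbed Machines}

This section defines robust safety and the discrete machines that are later embedded into flows.

\subsection{Robust Safety in Differential Dynamic Logic}

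For a vector $f$ of rational polynomials and closed rational boxes $I,U$, the sentence
\[\Safe(f,I,U)\;\equiv\;\forall_I x\,[x'=f(x)]\;x\notin U\]
says that no solution starting in $I$ ever meets $U$.
Its quantifier is bounded and its postcondition is a disjunction of strict inequalities, so it is a strict sentence of robust \dL.
It lies outside the complete fragment of \cite{AP} only because the evolution has no bound.

Fix a closed ball $K$ and an order $r$.
The instance $(f,I,U)$ is \emph{robustly safe with radius $\varepsilon$} if, for every $C^r$ field $g$ with $\|g-f\|_{C^r(K)}\le\varepsilon$, all solutions of $x'=g(x)$ from $I$ stay in $K\setminus U$ forever.
It is \emph{robustly unsafe with radius $\varepsilon$} if all these solutions reach the interior of $U$ without leaving $K$.

\subsection{Machines}

The \emph{primitive gates} on $\R^4$ are the identity, the transpositions of adjacent coordinates, and the maps that replace $x_1$ by
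\[-x_1,\qquad 2x_1,\qquad x_1/2,\qquad x_1+x_2,\qquad N:\ x_1e^{x_2},\qquad T:\ x_1+\ell .\]
Here $\ell$ is a parameter close to $1$.
For every $\ell$, inverses of primitive gates are compositions of primitive gates.

A \emph{machine} is a finite graph with an initial and an accepting state.
Every non-accepting state has one of two forms.
Either it has one outgoing edge $e$, with a primitive gate $g_e$ and domain $\Delta_e=[-3,3]^4$, or it is a \emph{test} with two identity edges and domains $[-3,3]^4\cap\{\pm x_1\ge\frac14\}$.

A \emph{perturbation} $v$ assigns to each edge a $C^r$ map $v_e:\Delta_e\times[-1,1]\to\R^5$, and $\|v\|$ is the largest of their $C^r$ norms.
In the perturbed machine, edge $e$ acts by
\[(x,z)\mapsto(g_e(x),0)+v_e(x,z).\]
The extra coordinate $z$ is only needed for the embedding into a flow.

\subsection{The Interpreter}

Pushing a digit $\sigma=\pm1$ onto a coordinate is the map $x_i\mapsto\sigma\ell+x_i/4$.
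If $|x_i|\le2$, a test then reads $\sigma$ with a margin, and the digit can be popped again.
Each coordinate is therefore a stack that holds a real number underneath its digits.
These four numbers are the \emph{data}.

Fix once and for all a machine $M$ that keeps its \emph{memory} in two stacks with end markers on coordinates 3 and 4.
It interprets, with linear space overhead, a binary Turing machine stored there, called the \emph{program}.
The program may read its own text.
It may also command $M$ to apply a primitive gate to the data, to report the sign of the first data coordinate, or to accept.
Data will always have modulus at most $2$, and signs will only be requested with a margin.

To reach the data under stack 3, the machine pours that stack onto coordinate 2, from there onto coordinate 1, and swaps coordinates 1 and 3.
Stack 4 is handled likewise.
Thus, apart from the commanded gates, $M$ only permutes coordinates and applies affine maps to single coordinates.
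When a command ends, the state and memory of $M$ depend only on the configuration of the program.
Write $M(\ell,v)$ for $M$ with parameter $\ell$ and perturbation $v$.

\section{Words that Cancel Errors}\label{sec:words}

This section assumes that any sequence of operations can be executed, and studies errors to first order.
Fix $k\ge3$, let $p\to0$ through powers of $2$, and put $\eta=p^k$.
The notations $X\lesssim Y$ and $X=O(Y)$ allow a constant that is independent of $p$, but may depend on $k$ and on the bounded set under consideration.
\emph{Exponents written $O(1)$ are absolute and do not depend on $k$.}

\subsection{Words and Their Errors}

Operations take place at the vertices of a graph, called \emph{sites}.
A \emph{letter} is one of the following:
\begin{itemize}
\item a \emph{move} to an adjacent site, which acts as the identity map and has an opposite move;
\item the transposition $S$ of coordinates 3 and 4;
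\item a map of the first three coordinates that is a primitive gate other than $T$, or that replaces $x_i$ by $x_i+ax_j$, $x_ie^{ax_j}$, $\eta^{\pm1}x_i$ or $x_i+a$, where $j\neq i$ and $a=O(1)$ is dyadic.
\end{itemize}
Letters other than moves have a separate copy at each site.
Conjugation by permutations makes these maps available on all four coordinates.

A \emph{word} is a path of letters, applied from left to right, whose length does not depend on $p$.
Its letterwise inverse is $w^{-1}$.
A \emph{relator} is a word that returns to its first site and acts as the identity.
A word is \emph{tame} if, on bounded subsets of $\mathbb C^4$, its prefixes are bounded uniformly in $p$ and have inverse derivative $\lesssim\eta^{-O(1)}$, and if they move the origin by $O(p)$.

An \emph{error assignment} gives each letter $a$ an entire vector field $v_a$ that is $\lesssim1$ wherever $x$ and $a(x)$ are bounded.
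It models the replacement of $a$ by $a\circ(\mathrm{id}+\varepsilon v_a)$.
First-order errors of words obey
\begin{equation}\label{eq:cocycle}
v_{w_1w_2}=v_{w_1}+w_1^*v_{w_2},\qquad w^*v=(Dw)^{-1}\,v\circ w .
\end{equation}
Tame words have error $\lesssim\eta^{-O(1)}$.
A field is \emph{negligible} if it is $\lesssim\eta^{k-O(1)}$ on every complex ball $|x|\le C\eta$.
Let $\jets$ be the space of polynomial fields of degree at most $k$, and let $\jet v\in\jets$ be the Taylor polynomial of $v$ at $0$.
For tame $w$, the field $v_w-\jet v_w$ is negligible.

The words constructed below do not depend on the error assignment.

\subsection{Linear Operations on Errors}

\begin{lemma}[Frames]\label{lem:frames}
For every linear map $A:\jets\to\jets$ with entries in $\Q[p]$, there are tame words $g_1,\dots,g_L$ without moves such that, for all entire $v\lesssim1$,
\[\jet\sum_i g_i^*v=A\,\jet v+O(\eta^k).\]
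\end{lemma}

The proof is in Appendix~\ref{app}.
The words $g_i$ sample $v$ on a small grid and use the nonlinear gate to turn the sampled displacements into prescribed fields.
Conjugating by them adds their own errors, but those can be removed too.

\begin{lemma}[Error Operators]\label{lem:op}
For every such $A$ and every tame relator $\rho$, there is a tame relator $A[\rho]$ whose error is $A\,\jet v_\rho$ up to a negligible field.
\end{lemma}
\begin{proof}
Let $W_A(\rho)=\prod_i g_i\rho g_i^{-1}$.
By \eqref{eq:cocycle}, its error is $\sum_i g_i^*v_\rho+\Omega_A$, where $\Omega_A$ is the error of $W_A(1)$ and $1$ is the empty word.
Put
\[\ngt(\rho)=W_{-\mathrm{id}}\bigl(\rho\,W_{-\mathrm{id}}(1)\bigr).\]
Up to $O(\eta^{k-O(1)})$, its error has jet
\[-\jet(v_\rho+\Omega_{-\mathrm{id}})+\jet\Omega_{-\mathrm{id}}=-\jet v_\rho.\]
Now take $A[\rho]=W_A(\rho)\,\ngt(W_A(1))$.\qed
\end{proof}

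This construction is only ever nested to an absolutely bounded depth, so the exponents $O(1)$ stay absolute.
In particular, every tame word $w$ has a \emph{true inverse} $\bar w=w^{-1}\ngt(ww^{-1})$, for which $w\bar w$ has negligible error.

\subsection{Corrected Gates}

An error that amounts to a change of coordinates cannot be detected, and it does no harm.
The next lemma, proved in Appendix~\ref{app}, implies that relators detect all other errors.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $\Gamma$ be the group generated by the primitive gates other than $T$.
Every map $\gamma\mapsto v_\gamma$ from $\Gamma$ to $\jets$ that satisfies \eqref{eq:cocycle} on jets has the form $v_\gamma=\jet(\gamma^*h-h)$ for a unique $h\in\jets$.
If it vanishes on the gates of the first three coordinates, then $h=u(x_4)\partial_4+O(|x|^k)$ for a polynomial $u$.
\end{lemma}

Given a field $h_c$ for each site $c$, the \emph{defect} of a word $w$ from $c$ to $c'$ is
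\[v_w-(w^*h_{c'}-h_c).\]
Defects also obey \eqref{eq:cocycle}, and the defect of a relator is its error.

\begin{proposition}[Correction]\label{prop:correct}
There are fields $h_c\in\jets$, depending linearly on the errors of the primitive letters at $c$ only, with the following properties.
\begin{enumerate}
\item If $a$ is a move or a primitive gate other than $T$, there is a tame word $\hat a$, consisting of a relator followed by $a$, with negligible defect.
\item At each site $c$ there is a tame word $\hat T$ that acts as $x\mapsto x+\eta e_1$.
Its defect is $b_c\partial_1$ plus a negligible field, where the number $b_c$ depends linearly on the errors at $c$ only.
\item If the letters on the first three coordinates have no error, then $h_c=u_c(x_4)\partial_4+O(|x|^k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The error jets of the primitive letters at a site form a finite-dimensional space.
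Consider the subspace on which all relators in these letters have error jet zero.
By Lemma~\ref{lem:rigid}, its elements correspond to fields $h$.
Fix a rational projection onto this subspace that preserves the assignments described in (3), and let $h_c$ correspond to the projected assignment.
This gives (3).

For (1), suppose that all relators made of primitive letters at the endpoints of $a$, and of $a^{\pm1}$, have error jet zero.
Then the defect of $a$ has jet zero.
For a gate this is the definition of $h_c$.
For a move, the relators $aa^{-1}$ and $a\gamma a^{-1}\gamma^{-1}$ show that the jet of the defect is $\Gamma$-invariant, so it vanishes by uniqueness.
By linear algebra, for a general assignment the jet of the defect therefore equals $\sum_iA_i\,\jet v_{\rho_i}$, with finitely many fixed relators $\rho_i$ and rational maps $A_i$.
Take $\hat a=\bigl(\prod_i(-A_i)[\rho_i]\bigr)a$.

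For (2), let $D(x)=2x$ and let $F$ negate $x_2,x_3,x_4$.
By (1), there are words $\hat D$, $\widehat{D^{-1}}$ and $\hat F$ with negligible defect.
Let $a$ be the translation by $\eta e_1/2$, with defect $v$.
Up to a negligible field, the relator $\rho=\hat D\,a\,a\,\widehat{D^{-1}}\,\bar a$ has error
\[Lv=D^*(v+a^*v)-v.\]
In the coordinates $x/\eta$, the operator $L$ on $\jets$ is rational and independent of $p$.
It multiplies terms of degree $j$ by $2^j-1$, up to terms of lower degree.
Hence some $A$ that does not raise degrees satisfies $ALv\equiv-v$ modulo constant fields.
In the coordinates $x$, its entries lie in $\Q[\eta]$.
So $A[\rho]\,a$ has constant defect up to a negligible field.
The word $\hat T=(A[\rho]\,a\,\hat F)^2$ cancels all components of this constant except the first.\qed
\end{proof}

\subsection{Errors that Depend on a Counter}

A machine that executes a word has to store its position in that word, and the errors depend on what is stored.
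A \emph{code} is a string $s\in\mathbb F_2^J$.
A \emph{polynomial in $s$} means a polynomial of degree less than $r$ in the digits $(-1)^{s_i}$.
The \emph{positions} of a word are its two ends and the gaps between its letters.

\begin{lemma}[Masking]\label{lem:mask}
Fix $r$ and finitely many pairs $(w,\bar w)$ of nonempty words such that $w\bar w$ is a relator.
For suitable $J$ and $n$, the positions of the words $w^\sharp=(w\bar w)^nw$ have codes with the following properties.
All ends have code $0$, and all other codes are nonzero and pairwise distinct.
If each letter $a$ between codes $s$ and $s'$ has error $\varphi_a(s)+\varphi'_a(s')$ with polynomials $\varphi_a,\varphi'_a$, then $w^\sharp$ has error
\[v_w[\theta]+v_{w\bar w}[\theta'].\]
Here the brackets name the error assignment, $\theta_a=\varphi_a(0)+\varphi'_a(0)$, and $\theta'_a$ is a fixed linear combination of values of $\varphi_a$ and $\varphi'_a$.
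\end{lemma}

The proof is in Appendix~\ref{app}.
If $\bar w$ is a true inverse, the second term is negligible.
Then $w^\sharp$ behaves as $w$ would if the counter always showed $0$.

\section{Robust Self-Simulation}\label{sec:self}

The central step is a program with which $M$ simulates itself more accurately than it runs.

\begin{theorem}[Self-Simulation]\label{thm:self}
There are $r$, $C$, $\varepsilon_0>0$ and a program with the following property.
Whenever $\|v\|\le\varepsilon_0$ and $|\ell-1|\le\varepsilon_0$, there are $\ell^+$, $v^+$ and, for each state $q$, an embedding $\chi_q$ into the configurations of $M$ such that:
\begin{enumerate}
\item $\|v^+\|\le\frac12\|v\|$ and $|\ell^+-\ell|\le C\|v\|$.
\item If $M(\ell^+,v^+)$ steps from $(q,\xi)$ to $(q',\xi')$, then $M(\ell,v)$ runs from $\chi_q(\xi)$ to $\chi_{q'}(\xi')$ in at least one step, without accepting.
If $q'$ is accepting, it then accepts.
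\item $\ell^+$ and $\chi_q$ are computable from $\ell$ and finitely many derivatives of $v$ of order less than $r$.
The chart $\chi_q$ is $C\|v\|$-close in $C^r$ to an affine chart that depends only on $\ell$.
\end{enumerate}
\end{theorem}

The proof takes up this section.
Its parameters are a large even number $k$ and a small power of two $p$, both chosen at the end.
Set
\[r=k^4,\qquad p_1=p^{k^2},\qquad \eta=p_1^k,\qquad\text{so that}\qquad p^r=p_1^{k^2}=\eta^k .\]
Section~\ref{sec:words} is used twice.
\emph{Outer} words use it with parameters $(p_1,k)$ and are accurate on data of size $\eta$.
\emph{Inner} words use it with parameters $(p,k^2)$ and are accurate on data of size $p_1$.

\subsection{Outer Words}\label{sec:outer}

The simulated point $y$ is stored as the data $x=\eta y$.
The sites are the states of $M$, one \emph{hub}, and the intermediate sites described below.
The simulation passes from site to site by outer words.
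Each outer word ends with a corrected move, and hence with a move letter.

\subsubsection{Gates.}
A linear gate $a$ is simulated by $\hat a$.
The gate $N$ acts on $y$ as $y_1\mapsto y_1e^{\eta y_2}$, so it is simulated by a chain of $1/\eta$ sites that each execute $\hat N$.
The gate $T$ is simulated by a single outer word that moves to the hub, executes $\hat T$ there, and moves on.
All edges with gate $T$ therefore share the same length error.

\subsubsection{Tests.}
Before a sign is read, each test domain is squeezed into a small cluster.
By Weierstrass approximation in $e^y$, fix a finite sum $\sigma(y)=\sum_jc_je^{jy}$ with dyadic $c_j$ such that $|\sigma\mp1|$ and $|\sigma'|$ are below $\frac1{16}$ on $\pm[\frac14,3]$.
The map
\[Q(y_1,y_2)=\bigl(\sigma(y_1)+y_2/16,\;y_1/16\bigr)\]
is a composition of primitive gates for $\ell=1$, because conjugating a translation of $y_2$ by $y_2\mapsto y_2e^{jy_1}$ adds a multiple of $e^{jy_1}$ to $y_2$.
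In the coordinates $y_1,y_2$, it maps a complex neighbourhood of each test domain into itself with Lipschitz constant at most $\frac12$.
For $m=\log_2(1/\eta)$, the first coordinate of $Q^m$ is therefore $\xi_\pm+O(\eta)$.
Here $\xi_\pm$ is an $m$-bit approximation to the first coordinate of the fixed point, which has modulus in $[\frac34,\frac54]$.

A chain of sites spells out $Q^m$ gate by gate as above, except that each $\hat T$ is executed at its own site.
Then the sign is read.
For each outcome, another chain spells out $Q^{-m}$.
In these chains, $T^{-1}$ is written as $T$ between two negations, and this $T$ uses the site of the corresponding $T$ in $Q^m$ as its hub.
The length errors then cancel in pairs.

Reading the sign is a new letter $B_\pm$, which multiplies $x_1$ by $1/\eta$, reads its sign, and scales it back.
It acts as the identity, and its error is controlled where $x_1/\eta$ and the other coordinates are bounded.
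Let $Z(x)=(\eta(\xi_\pm+x_1),x_2,x_3,x_4)$.
Then $\rho=ZB_\pm Z^{-1}$ is a tame relator to which Lemma~\ref{lem:op} applies.
The outer word for reading the sign is
\begin{equation}\label{eq:test}
B_\pm\,Z^{-1}\,\ngt(\rho)\,Z
\end{equation}
followed by a corrected move.
The error of \eqref{eq:test}, pulled back by $Z$, is $v_\rho+v_{\ngt(\rho)}$.
This is negligible, and the data lies in the image under $Z$ of a ball of radius $O(\eta)$.
On that data, the true inverse of the final move serves as a true inverse of the whole word.

\subsubsection{Codes.}
The graph of sites has bounded degree, and the outer words have a number of shapes that is independent of $p$.
Label each move letter with its shape and its role in that shape, so that either endpoint can be computed from the other.
Replace each shape $w$ by $w^\sharp$ from Lemma~\ref{lem:mask}.
Its position codes are the \emph{outer codes} $t$.
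Between outer letters, the data is always $O(p_1)$.

\subsection{Two Counters that Hide Each Other}

Reading $t$ magnifies it, and errors made at that moment depend arbitrarily on $t$.
To cancel them, each outer letter is executed by an inner word, whose positions have \emph{inner codes} $s$.
The two codes are never read at the same time.

The program keeps the current site $c$ in its memory.
It \emph{hides} a code by pushing its digits onto a data coordinate and multiplying that coordinate by $p$.
The code $s$ is hidden on coordinate 1 and $t$ on coordinate 4.
From now on, data means the numbers underneath the codes.
The program runs two kinds of routines.
Each ends by hiding its code again and erasing everything from the work tape except $c$ and a short message.

\subsubsection{Routines that Read $t$.}
A \emph{$t$-routine} leaves $s$ hidden.
Its message is one of the following requests.
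\begin{itemize}
\item $\get$: report the next outer letter, without distinguishing $B_+$ from $B_-$.
If $c$ is the accepting state, accept instead.
\item $S$: swap data coordinates 3 and 4.
\item Move $(c,t)$ forwards or backwards across a given outer letter $a$, without changing the data.
\end{itemize}
These moves are well defined.
A nonzero $t$ determines its word and its position.
For $t=0$, the next word is determined by $c$ and $a$, and the previous word by the label of its final move letter $a$.

\subsubsection{Routines that Read $s$.}
The sites for inner words are the pairs $(c,t)$.
The inner word for an outer letter $a$ is $w_a^\sharp$, where
\[w_a=\get\;\ngt(\get)\;\hat m_a\quad(a\ne S),\qquad w_S=\get\;\ngt(\get)\;\hat S\,\hat m_S .\]
Here $m_a$ is the forward move across $a$, and $\get$ counts as an identity letter.
Different letters $a$ have different nonzero codes.

The inner letters $\get$, $S$ and the moves are executed by $t$-routines.
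An \emph{$s$-routine} leaves $t$ hidden.
It executes the current inner letter if that letter acts on the first three coordinates, advances $s$, and issues the next request, if any.
At $s=0$ it selects $w_a^\sharp$ from the answer to $\get$, first reading the sign if $a=B_\pm$.
Other answers to $\get$ are discarded.
If $a$ is a map of the first three coordinates, the last $s$-routine of $w_a^\sharp$ applies it.
Every $s$-routine ends with the same identity edge of $M$.

\subsubsection{Cost.}
Letters are reduced to primitive commands as follows.
\begin{itemize}
\item A shear $x_i\mapsto x_i+ax_j$ is a product of shears with coefficients $\pm2^{-n}$.
For $2^{-n}\ge\eta^2$, such a shear is the unit shear conjugated by a contraction of $x_j$.
For larger $n$, it is an iterated commutator of these, of a depth independent of $p$.
\item The map $x_1\mapsto x_1e^{ax_2}$ is a commutator of $x_3\mapsto x_3+ax_2$ and $x_1\mapsto x_1e^{x_3}$.
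\item A translation by $a\ell$ is a commutator of $T$ and a shear.
The translations used have $|a|=O(p)$ and only need the case $2^{-n}\ge\eta^2$.
\end{itemize}
The parameters from Lemma~\ref{lem:frames} are truncations of fixed polynomials in $\Q[p]$.
Since rationals have eventually periodic binary expansions, their terms $\pm2^{-n}$ can be listed with counters of $O(\log\log(1/p))$ bits.
Naming a site and computing $\xi_\pm$ take space linear in $\log(1/\eta)$, with an absolute constant.
All tables have a size independent of $p$.

Thus the memory has at most $C_0\log(1/\eta)+C_k$ digits, with $C_0$ absolute.
The simulation of one edge of $M$ therefore takes $\lesssim\eta^{-O(1)}$ steps, and the data is never contracted by more than a factor $\lesssim\eta^{-O(1)}$.
Without perturbation, the simulation is exact for every $\ell$ near $1$.

\subsection{First-Order Error}

Give each step of a routine a \emph{reference point}.
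It is the unperturbed position of that step for $\ell=1$ and $z=0$, when the routine starts with data $0$ and the code it does not read is replaced by the number $0$.
A routine that reads the sign starts with $x_1=\eta\xi_\pm$ instead.
The actual unperturbed position is within $O(p)$ of the reference point, even for $y$ in a fixed complex neighbourhood of $\Delta_e$.

At the $i$-th step of the simulation, split the perturbation as $P_i+R_i$, where $P_i$ is its Taylor polynomial of degree $r-1$ at the reference point.
The \emph{first-order error} of a path is computed by \eqref{eq:cocycle} from the $x$-components of the $P_i(\cdot,0)$, with $\ell=1$.

\begin{lemma}\label{lem:first}
There are polynomial fields $H_q$ and a number $b$, linear in the $P_i$, with the following property.
For every edge $e:q\to q'$, the first-order error of its simulation, in the coordinates $y$, is
\[g_e^*H_{q'}-H_q+O(\eta^{k-O(1)}\|v\|)\]
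on a fixed complex neighbourhood of $\Delta_e$, with an additional term $b\,\partial_1$ if $g_e=T$.
\end{lemma}
\begin{proof}
The edges and reference points of a routine depend only on $c$, its message, the code it reads, and any sign it reads.
The coordinate that carries the other code is only permuted and transformed affinely on its own.
So the error of the routine is a polynomial in that other code, with values $\lesssim\eta^{-O(1)}\|v\|$.
By linearity, the two kinds of routines can be treated separately.

\emph{Errors of $t$-routines.}
These depend on the inner letter and the inner site, and polynomially on $s$.
Letters on the first three coordinates contribute nothing.
Apply Lemma~\ref{lem:mask} and Proposition~\ref{prop:correct} with the inner parameters.
They give fields $h_{(c,t)}$ for which each $w_a^\sharp$ has defect
\[\lesssim p_1^{k^2-O(1)}\eta^{-O(1)}\|v\|\le\eta^{k-O(1)}\|v\|\]
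on data of size $O(p_1)$.
By part (3) of the proposition, $h_{(c,t)}$ is invariant, to the same accuracy, under the map that the last $s$-routine applies.
The terms $h_{(c,t)}$ therefore telescope along the simulation.
Only those at $(q,0)$ and $(q',0)$ remain.

\emph{Errors of $s$-routines.}
Add these up along the execution of one outer letter $a$ from $(c,t)$ to $(c',t')$.
The sequence of inner codes and messages is determined by $a$, because $\get$ is only executed at $(c,t)$.
So the sum has the form $\varphi_a(t)+\varphi'_a(t')$, where the polynomials depend only on $a$, $c$ and $c'$.
Their values are entire fields, and they are $\lesssim\eta^{-O(1)}\|v\|$ because inner words are tame.
Lemma~\ref{lem:mask} and Proposition~\ref{prop:correct} now apply with the outer parameters.
The terms $h_c$ telescope.
By Section~\ref{sec:outer}, the only length error that survives is that of the hub.

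In both cases there are $\lesssim\eta^{-O(1)}$ remainders, and transporting each to the coordinates $y$ costs a factor $\lesssim\eta^{-O(1)}$.
Take $H_q(y)=\eta^{-1}(h_q+h_{(q,0)})(\eta y)$ and $b=b_{\mathrm{hub}}/\eta$.\qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:self}}

All simulations that arrive at a state $q$ end with the same identity edge at the same reference point.
Let $\psi_q(y)$ be the $z$-component of its polynomial $P_i$, evaluated at the unperturbed position with data $\eta y$.
Define $\chi_q(y,z')$ to be the configuration with site $q$, both codes $0$, and
\[\text{data }\ \eta\,(y+H_q(y)),\qquad z=\psi_q(y)+\eta^{k/2}z' .\]
Put $\ell^+=\ell+b$.
These definitions give (3).

For fixed $p$ and small $\varepsilon_0$, the charts are embeddings on a fixed box around all edge domains and their images.
Moreover, the perturbed run follows the same edges as the unperturbed one, since all domains are respected with a margin.
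Define $v_e^+$ so that this run, read in the charts, is the edge $e$ of $M(\ell^+,v^+)$.
This gives (2), and it remains to estimate $v^+$.
Below, $C_p$ denotes constants that may depend on $p$.

Let $F_i$ and $G_i$ be the unperturbed and perturbed maps from $(y,z')$ to the position after $i$ steps.
Then $\|G_i-F_i\|_{C^r}\le C_p\|v\|$.
Let $F_{i\to}$ be the unperturbed remainder of the path, and replace the perturbed steps by unperturbed ones, starting from the end.
Since $F_{i\to}$ is smooth, the steps contribute
\[\sum_i (DF_{i\to}\circ F_i)\,\bigl(P_i\circ F_{i-1}+R_i\circ G_{i-1}\bigr)\]
to the final position, up to $C_p\|v\|^2$ in $C^r$.
Only the polynomials $P_i$ have had their arguments changed, so no derivative of $v$ is lost.
The terms are bounded as follows.
\begin{itemize}
\item By Lemma~\ref{lem:first}, the $x$-components of the polynomial terms at $z=0$ cancel against the corrections $H_q$, $H_{q'}$ and $b$.
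By Cauchy's estimates, what is left has $C^r$ norm $\lesssim\eta^{k-O(1)}\|v\|$.
Passing from $\ell=1$ to the actual $\ell$ adds $C_p|\ell-1|\,\|v\|$.
\item The unperturbed $z$ is $0$ except before the first step, where it is $\eta^{k/2}z'$.
This adds $\lesssim\eta^{k/2-O(1)}\|v\|$.
\item Within $O(p)$ of the reference point, the $j$-th derivative of $R_i$ is $\lesssim p^{r-j}\|v\|$ for $j\le r$.
The derivatives of $G_{i-1}$ of orders $1$ to $r$ are $O(p)$, by Cauchy's estimates for $F_{i-1}$ and the smallness of $\varepsilon_0$.
The chain rule gives $\|R_i\circ G_{i-1}\|_{C^r}\lesssim p^r\|v\|=\eta^k\|v\|$.
Together these terms contribute $\lesssim\eta^{k-O(1)}\|v\|$ to the new $y$.
\item To first order, only the last step contributes to the final $z$.
Its polynomial part is removed by $\psi_{q'}$.
Its remainder contributes $\lesssim\eta^{k/2}\|v\|$ to the new $z'$.
\end{itemize}
Hence, with an absolute constant $\kappa$,
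\[\|v^+\|\le\bigl(C_k\,\eta^{k/2-\kappa}+C_p(\|v\|+|\ell-1|)\bigr)\|v\| .\]
Choose $k>2\kappa$, then $p$, and then $\varepsilon_0$, so that the factor is at most $\frac12$.\qed

\section{Incompleteness for Robust Safety}\label{sec:main}

The main result follows by iterating the self-simulation and embedding $M$ into a flow.

\begin{theorem}[Robust Undecidability]\label{thm:main}
There are $r\in\mathbb N$, a closed ball $K\subset\R^6$, a closed rational box $U$, and a nonempty open set $\mathcal U$ of $C^r$ vector fields on $K$ with the following property.
For every rational polynomial field $f\in\mathcal U$, an algorithm computes from a Turing machine $\TM$ a rational box $I$ with nonempty interior and a rational $\varepsilon>0$ such that:
\begin{enumerate}
\item if $\TM$ halts, then $(f,I,U)$ is robustly unsafe with radius $\varepsilon$;
\item if $\TM$ does not halt, then $(f,I,U)$ is robustly safe with radius $\varepsilon$.
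\end{enumerate}
\end{theorem}

Rational polynomial fields are dense in $\mathcal U$ by the Weierstrass theorem.

\subsection{The Tower of Simulations}

Let $\|v_0\|\le\varepsilon_1$ and $\ell_0=1$.
For small $\varepsilon_1$, Theorem~\ref{thm:self} can be applied forever.
It gives machines $M_j=M(\ell_j,v_j)$ with $\|v_j\|\le2^{-j}\varepsilon_1$ and $|\ell_j-1|\le2C\varepsilon_1$, where $M_j$ simulates $M_{j+1}$.

For $j\ge|\TM|^2$, let $X_j(\TM)$ be the set of initial configurations of $M_j$ whose memory holds the program and the input $(\TM,j)$, with data in $[-1,1]^4$ and $|z|\le1$.
On such an input the program runs a \emph{start-up phase}.
It runs $\TM$ for $\lfloor\sqrt j\rfloor$ steps and accepts if $\TM$ halts.
Otherwise it proceeds as follows.
\begin{enumerate}
\item It halves the data.
\item Reading its own text, it pushes the memory contents of $X_{j+1}(\TM)$ onto data coordinates 3 and 4.
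\item It multiplies the data by $\eta$, hides both codes $0$, and erases its input.
\item It begins the simulation at the site of the initial state of $M$.
\end{enumerate}
The instructions for this phase are a fixed part of the program text.
Since the input is erased, they do not affect Section~\ref{sec:self}.

\begin{lemma}\label{lem:tower}
Let $\varepsilon_1$ be small enough and $j\ge|\TM|^2$.
If $\TM$ halts, every run of $M_j$ from $X_j(\TM)$ accepts.
Otherwise every such run is infinite and never accepts.
\end{lemma}
\begin{proof}
The start-up phase uses only affine gates and $O(\sqrt j)$ digits of memory.
Its duration and its amplification of errors are therefore $2^{O(\sqrt j)}$, also when errors are measured in the data of $M_{j+1}$.
Now $2^{O(\sqrt j)}2^{-j}\varepsilon_1$ is uniformly small.
Hence the phase follows the intended edges, and it either accepts or ends in the image of $X_{j+1}(\TM)$ under the chart.

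If $\TM$ halts, the start-up phase accepts at some level.
By Theorem~\ref{thm:self}(2), acceptance propagates back to level $j$.
Suppose that $\TM$ does not halt.
If at all levels the runs last $n$ steps without accepting, then they last $n+1$ steps without accepting, because each consists of a start-up phase followed by the simulation of a run at the next level.
The claim follows by induction on $n$.\qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Represent the states of $M$ by large disjoint boxes in the half-space $x_1>0$ of $\R^5$.
Number the edges, and let edge $e$ act by
\[(x,z)\mapsto\bigl(g_e(x),\,\mu(\pm z+3e)\bigr)\]
with $\ell=1$ and the sign that preserves orientation.
For small $\mu>0$, this is a perturbation of norm below $\varepsilon_1/2$.
It embeds the disjoint union of the edge domains into $\R^5$.
By the disc theorem \cite[Ch.~8]{Hirsch}, it extends to the end map of a compactly supported smooth isotopy of the half-space.

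Suspend this isotopy by rotating the half-space in the $(x_1,x_6)$-plane.
The result is a smooth vector field on a ball $K\subset\R^6$ whose return map to $\{x_6=0,\,x_1>0\}$ extends the edge maps.
Return maps depend continuously on the field in $C^r$.
So every field in a small $C^r$ neighbourhood $\mathcal U$ induces a machine $M(1,v_0)$ with $\|v_0\|\le\varepsilon_1$.

Let $U$ be a thin rational box around the box of the accepting state.
After shrinking $U$ and $\mathcal U$, all flow tubes over edge domains lie in $K$, and those of edges that do not enter the accepting state miss $U$.

Given $f$ and $\TM$, put $j=|\TM|^2$.
The composition of the first $j$ charts maps $X_j(\TM)$ into the section.
By Theorem~\ref{thm:self}(2) and Lemma~\ref{lem:tower}, the solutions through its image reach the interior of $U$ if $\TM$ halts, and stay in $K\setminus U$ otherwise.

It remains to compute $I$ and $\varepsilon$.
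Each chart is close to a fixed affine one.
So, for a constant $C_1$, the image contains a disc of radius $C_1^{-j}$ about the image of the centre of $X_j(\TM)$.
This point is computable by Theorem~\ref{thm:self}(3), since the return map of a polynomial field is computable together with its derivatives.

On $C^r$-bounded sets, composition is Lipschitz for the $C^{r-1}$ norm.
Hence so are the passage from a field to its return map and the passage from $(\ell,v)$ to $(\ell^+,v^+,\chi)$.
Replacing $f$ by $g$ therefore moves the disc by at most $C_2^j\|g-f\|_{C^r}$.
For a large constant $C_3$ depending on $f$, take $\varepsilon=C_3^{-j}$, and let $I$ be a rational box within distance $C_3^{-j}$ of the computed point.
For every $g$ within $\varepsilon$ of $f$, each point of $I$ lies on a short solution arc through the corresponding disc.\qed

\subsection{Consequences for Proof Calculi}

The complement of the halting problem is not semi-decidable, so robust safety is not semi-decidable either.
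In particular, safety is not quasi-decidable with respect to smooth perturbations.

\begin{corollary}
For every rational polynomial $f\in\mathcal U$, no algorithm decides $\Safe(f,I,U)$ on all instances that are robustly safe or robustly unsafe.
\end{corollary}

Incompleteness also cannot be avoided by restricting attention to generic coefficients.

\begin{corollary}[Open Sets of Unprovable Safety]
Fix a rational polynomial $f\in\mathcal U$ and a sound calculus for \dL{} whose theorems are recursively enumerable.
There are a box $I$ and $\varepsilon>0$ such that, for every rational polynomial field $g$ with $\|g-f\|_{C^r(K)}<\varepsilon$, the sentence $\Safe(g,I,U)$ is valid and unprovable.
\end{corollary}
\begin{proof}
By the recursion theorem, there is a Turing machine $\TM$ that computes its own pair $(I,\varepsilon)$ from Theorem~\ref{thm:main} and then searches for such a field $g$ together with a proof of $\Safe(g,I,U)$.
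If the search succeeded, $\TM$ would halt and the proved sentence would be false.
So the search fails.
Then $\TM$ does not halt, and all these sentences are valid.\qed
\end{proof}

For each of these fields, every version of the safety sentence with a bounded evolution is provable by \cite{AP}.
Only the passage to unbounded time fails.

\section{Conclusion}

Topological robustness separates reachability from safety.
It yields completeness for the former, while the latter stays undecidable on an open set of smooth flows on a compact ball.
A complete calculus for unbounded safety therefore has to assume more than the persistence of truth under smooth changes of the model, for example tolerance of time-varying noise.

The order $r$ obtained here is large and has not been optimized.
The proof does not determine the least possible order or the least possible dimension.

\appendix
\section{Additional Proofs}\label{app}

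Write $E=\sum_ix_i\partial_i$ and $Y=x_1x_2\partial_1$, so that $N$ is the time-one map of $Y$.

\begin{proof}[of Lemma~\ref{lem:frames}]
At first, allow letters with parameters in $\Q[p]$.

\emph{Step 1: prescribing jets.}
For $m\ge2$, let $V_m$ be the set of rational homogeneous fields $u$ of degree $m$ with the following property: for each $a\in\Q[p]$, some word of permutations, negations, shears and exponential letters acts as $x+au(x)+O(|x|^{m+1})$.
Composition and conjugation show that $V_m$ is a subspace invariant under $SL_4(\Z)$.
By Zariski density it is invariant under $SL_4(\Q)$.
Group commutators show $[V_2,V_m]\subseteq V_{m+1}$.

The fields of degree $m$ are the sum of two non-isomorphic irreducible $SL_4$-modules: the divergence-free fields and the polynomial multiples of $E$.
The field $x_1x_2^{m-1}\partial_1$ lies in neither, so it generates them all.
Now $Y\in V_2$, and
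\[[x_2^2\partial_2,\;x_1x_2^{m-1}\partial_1]=(m-1)\,x_1x_2^m\partial_1 .\]
By induction, $V_m$ contains every field of degree $m$.

\emph{Step 2: sampling.}
Let $G=\{0,\dots,k^2+k\}^4$.
The words $g_i$ have the form $g(x)=pq+\eta\,n(x)$, where $q\in G$ and $n$ is a word in the letters of Step~1.
They are tame, and
\[\eta\,g^*v=(Dn)^{-1}\sum_{m\ge0}\frac{\eta^m}{m!}\,D^mv(pq)\,n^{\otimes m}.\]
Only terms with $m\le k$ contribute to the jet.
Lagrange interpolation on the grid $pG$ expresses each $D^mv(pq)$ with $m\le k$, up to $O(\eta^k)$, as $p^{-m}$ times a fixed rational combination of the values of $v$ on the grid.
For $m=0$ this expression is exact.
Since $\eta=p^k$, for any list of such words,
\[\eta\Bigl(\jet\sum_ig_i^*v-A\,\jet v\Bigr)=\sum_{q\in G}B_q\,v(pq)+O(\eta^{k+1}),\]
with linear maps $B_q:\R^4\to\jets$ whose entries lie in $\Q[p]$.
It suffices to make all $B_q$ vanish.

\emph{Step 3: solving degree by degree.}
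The degree-zero part of $B_q$ is a matrix determined by $A$, plus $\sum_iL_i^{-1}$.
Here the $L_i=Dn_i(0)$ are the linear parts of the words based at $q$.
An off-diagonal matrix with a single entry is a shear plus $-\mathrm{id}$, and multiplication by a permutation moves that entry to the diagonal.
So every matrix over $\Q[p]$ is a sum of available matrices $L_i^{-1}$, and degree zero can be solved.
Add pairs $\pm L$ of integer matrices until the rational $L_i^{-1}$ at each $q$ span all matrices.

Suppose that the parts of degree less than $j$ vanish, where $1\le j\le k$.
Precompose $n_i$ with a word $x+u_i(x)+\cdots$ from Step~1, with $u_i$ homogeneous of degree $j+1$.
This leaves the lower degrees unchanged, and adds
\[b\mapsto-\sum_iDu_i(x)\,L_i^{-1}b\]
to the degree-$j$ part of $B_q$.
Every field of degree $j$ has the form $\partial u/\partial x_1$, and the $L_i^{-1}$ span all matrices.
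So this addition can be any linear map into the fields of degree $j$, which completes the induction.

Finally, replace all parameters by dyadic approximations within $O(\eta^{k+1})$.
This changes each $g_i^*v$ by $O(\eta^k)$.\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:rigid}]
All identities are meant on jets.
The proof uses the theorem that $H^1(SL_n(\Z),V)=0$ for $n\ge3$ and every finite-dimensional real representation $V$; see \cite[\S16]{BMS} and \cite[Ch.~IX]{Margulis}.
After subtracting a coboundary $\gamma^*h-h$, the cocycle thus vanishes on $SL_4(\Z)$.

A linear gate $\gamma$ conjugates a finite-index subgroup of $SL_4(\Z)$ into $SL_4(\Z)$.
By \eqref{eq:cocycle}, $v_\gamma$ is fixed by a finite-index subgroup, and hence by $SL_4(\R)$.
So $v_\gamma$ is a constant multiple of $E$.
This constant is additive in $\gamma$.
It vanishes for negations and permutations, and it has a common value $\beta$ for the four coordinate doublings.

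Let $u=v_N$, with homogeneous parts $u_j$, and let $D(x)=2x$.
Since $N^*E=E-Y$ and $D^*Y=2Y$, the relation $DND^{-1}=NN$ gives
\[8\beta\,Y+D^*u=u+N^*u .\]
The map $D^*$ multiplies degree $j$ by $2^{j-1}$.
Degrees $0$ and $1$ give $u_0=u_1=0$, and degree $2$ then gives $\beta=0$.
Higher degrees show that $u=0$ as soon as $u_2=0$.

Doubling $x_2$ conjugates $N$ to $N^2$, and the other doublings commute with $N$.
Hence $u_2=x_2\sum_ia_ix_i\partial_i$.
The shears that add $x_2$ to $x_3$ or to $x_4$ commute with $N$, so $a_2=a_3=a_4$.
Therefore
\[u_2=(a_1-a_2)Y+a_2x_2E.\]
The gate $N$ also commutes with its copy on coordinates 3 and 4, which is generated by $Y'=x_3x_4\partial_3$.
In degree $3$, this relation reads $a_2[Y,x_4E]=a_2[Y',x_2E]$.
That is $a_2x_4Y=a_2x_2Y'$, so $a_2=0$.
Subtracting the coboundary of a multiple of $E$ removes the remaining multiple of $Y$ and does not affect the linear gates.
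The cocycle is then zero.

A field fixed by $SL_4(\Z)$ is a multiple of $E$, and $N$ does not fix $E$.
So $h$ is unique.
Finally, suppose that $h$ is fixed by the gates of the first three coordinates.
Invariance under $SL_3(\Z)$ gives
\[h=u(x_4)\partial_4+\phi(x_4)(x_1\partial_1+x_2\partial_2+x_3\partial_3).\]
Invariance under $N$ gives $\jet(\phi\,Y)=0$, so the second summand is $O(|x|^k)$.\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:mask}]
Let $n=2^d-1$ and $J=3d$.
Group the positions of $w^\sharp$ into classes according to their place in the cyclic word $w\bar w$.
Classes strictly inside $\bar w$ have $n$ members, and all others have $n+1$.

For each class of each word, choose independently a uniformly random linear map $\mathbb F_2^d\to\mathbb F_2^J$, with image $H$.
Assign codes as follows.
\begin{itemize}
\item A class strictly inside $\bar w$ receives the codes $H\setminus\{0\}$.
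\item A class strictly inside $w$ receives a uniformly random translate of $H$.
\item The classes of the two ends of $w$ receive $H$, with $0$ placed at the respective end of $w^\sharp$.
\end{itemize}
There are $O(2^d)$ positions, and each unintended coincidence of codes has probability $2^{-3d}$.
The probability that one of the random maps has fewer than $r$ linearly dependent coordinate functions is $O(J^r2^{-d})$.
For large $d$, some choice avoids both events.

Then every nonconstant product of fewer than $r$ distinct digits sums to zero over each translate of each $H$.
So the sum of a polynomial $\varphi$ over any such translate is the same value $\Sigma\varphi$, namely $2^d$ times its mean on $\mathbb F_2^J$.

Since $w\bar w$ is a relator, all copies of one letter of $w\bar w$ are preceded by the same map.
Their errors can therefore be added before they are pulled back.
For a letter $a$ of $w$, the sum is $\Sigma\varphi_a+\Sigma\varphi'_a$.
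For a letter of $\bar w$, the code $0$ is missing on both sides, so the sum is
\[\theta'_a=\Sigma\varphi_a+\Sigma\varphi'_a-\theta_a.\]
The total error is $v_w[\theta]+v_{w\bar w}[\theta']$.\qed
\end{proof}

\end{document}
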